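\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,float}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\floatstyle{ruled}
\newfloat{algorithm}{t}{loa}
\floatname{algorithm}{Algorithm}

\newcommand{\OO}{\mathcal O}
\newcommand{\Clear}{\textsc{Clear}}
\newcommand{\Sol}{\mathit{Sol}}
\DeclareMathOperator{\spl}{split}
\DeclareMathOperator{\tail}{tail}

\title{A Nearly Single-Exponential Parameterized Algorithm\\ for Directed Feedback Vertex Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
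In the Directed Feedback Vertex Set problem (DFVS), we are given a directed graph with $n$ vertices and $m$ arcs, and we look for at most $k$ vertices that meet every directed cycle. Since the problem was shown to be fixed-parameter tractable in 2008, the running time of every exact parameterized algorithm for general graphs has contained a factor $k!$. The best bound so far is $k!\,2^{o(k)}(n+m)$, due to Xiong and Xiao, and it has been open whether $2^{o(k\log k)}n^{\OO(1)}$ time is possible. We give a deterministic algorithm that runs in $2^{\OO(k\log^*k)}(n+m)$ time, where $\log^*$ is the iterated logarithm. The same bound holds for Directed Feedback Arc Set.
\end{abstract}

\section{Introduction}

A \emph{directed feedback vertex set} (dfvs) of a directed graph is a set of vertices that meets every directed cycle. Deciding whether there is a dfvs of size at most $k$ is the Directed Feedback Vertex Set problem (DFVS), one of Karp's NP-complete problems~\cite{Karp}. Chen, Liu, Lu, O'Sullivan and Razgon~\cite{Chen} proved that it is fixed-parameter tractable, with an algorithm running in $k!\,4^kn^{\OO(1)}$ time. Lokshtanov, Ramanujan and Saurabh~\cite{LRS} made the dependence on the input size linear, and Xiong and Xiao~\cite{XX} lowered the bound to $k!\,2^{o(k)}(n+m)$.

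The factor $k!$ has survived all of these improvements. Single-exponential time is known for computing a $2$-approximation~\cite{LMRSZ} and, very recently, for planar graphs~\cite{LSX}. For exact algorithms on general graphs, Lokshtanov, Saurabh and Xue~\cite{LSX} list even the bound $2^{o(k\log k)}n^{\OO(1)}$ as a major open problem. A still weaker question of Saurabh, recorded in~\cite{XX}, asks how large the constant $c$ in a bound $(k/c)^kn^{\OO(1)}$ can be made. In this paper we answer both questions, by replacing $k\log k$ in the exponent with $\OO(k\log^*k)$.

As in the earlier algorithms, the work is done in a compression step. Iterative compression~\cite{RSV} inserts the vertices one by one and maintains a minimum solution. After each insertion, the old solution together with the new vertex is a dfvs of size at most $k+1$. Hence $n$ calls to an algorithm for the following problem solve DFVS.

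\begin{problem}[DFVS Compression]
Given a directed graph $G$, an integer $k$, and a dfvs $W$ of $G$ with $|W|\le k+1$, find a minimum dfvs of $G$ if its size is at most $k$, and otherwise report that there is no dfvs of size at most $k$.
\end{problem}

The factor $n$ can be avoided by the main theorem of~\cite{LRS}, which specializes to DFVS as follows.

\begin{lemma}[\cite{LRS}]\label{lem:linear}
Let $f\colon\mathbb N\to\mathbb N$ satisfy $f(t)\ge t$ and $f(t)\ge 2f(t-1)$ for all $t\ge1$. If DFVS Compression can be solved in $\OO(f(k)(n+m))$ time, then DFVS can be solved in $\OO(f(k)\,k\,(n+m))$ time.
\end{lemma}

The theorem in~\cite{LRS} is phrased for a routine that accepts a dfvs $W$ of any size and takes $\OO(f(k)|W|(n+m))$ time. One obtains such a routine by deleting $W$, reinserting its vertices one at a time, and compressing after each insertion.

We solve DFVS Compression in $2^{\OO(k\log^*k)}(n+m)$ time, which gives our main result.

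\begin{theorem}\label{thm:main}
DFVS can be solved deterministically in $2^{\OO(k\log^*k)}(n+m)$ time.
\end{theorem}

We outline the idea before giving the details. It is convenient to delete arcs instead of vertices, and to measure a branching algorithm by the number of bits it has to guess. Call the vertices of $W$ \emph{terminals}, and fix an optimal solution $F$. If a terminal $y$ reaches no other terminal in $G-F$, then the part of $F$ that surrounds $y$ may be taken to be an important cut. The algorithms of~\cite{Chen,XX} guess this cut, dispose of $y$, and repeat. All the cuts together cost only $\OO(k)$ bits. The expensive part is to say which terminal comes next. This takes about $\log k$ bits each time, and it is the source of the factor $k!$.

We name only those terminals that can pay for their names. Let the \emph{weight} of a terminal $y$ be the number of terminals and solution arcs that $y$ reaches in $G-F$. Our main observation is that, once $y$ is known, the set of terminals that it reaches can be guessed with a number of bits linear in its weight, however large $W$ is. These terminals can then be handled by a recursive call, after which $y$ itself can be handled. This removes the whole weight of $y$ from the graph.

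If all terminals have weight at most $\log k$, we take any one of them. No name is needed, and the recursive call has fewer than $\log k$ terminals. Otherwise we name a lightest terminal among those of weight more than $\log k$. The name costs no more than the weight that is about to be removed, and every terminal passed to the recursive call has weight at most $\log k$. So two levels of recursion reduce the number of terminals from $k$ to $\log k$. There are $\OO(\log^*k)$ levels, and each costs $\OO(k)$ bits in total.

The reduction to arc deletion and the removal of one terminal by an important cut follow~\cite{Chen,Book,XX}. To find the terminals that $y$ reaches, we use an important cut towards an added sink. This device comes from the proof of Marx's anti-isolation lemma, as presented by Pilipczuk and Wahlstr\"om~\cite{PW}. The approximation algorithm of~\cite{LMRSZ} also guesses groups of terminals instead of their full order, at the price of a factor $2$ in the solution size. What is new here is the recursion on weights, which loses nothing in the solution size.

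\section{Preliminaries}

Logarithms are binary. For $x\ge1$, we write $\log^*x$ for the least positive integer $j$ such that the $j$-fold logarithm $\log^{(j)}x$ is at most $1$. Paths and cycles are directed. Unless we say otherwise, graphs have no loops and no parallel arcs. This loses nothing for DFVS, since a vertex with a loop belongs to every solution. A \emph{dfas} is a set of arcs that meets every cycle. Every vertex is reachable from itself. For $R\subseteq V(H)$, we write $\delta^+_H(R)$ for the set of arcs of $H$ with tail in $R$ and head outside $R$.

Let $X$ and $Y$ be disjoint vertex sets of a graph $H$. An \emph{$(X,Y)$-cut} is a set $S$ of arcs that meets every path from $X$ to $Y$. Its \emph{source side} is the set of vertices reachable from $X$ in $H-S$. If $S$ is inclusion-wise minimal and has source side $R$, then $S=\delta^+_H(R)$. An $(X,Y)$-cut $S$ is \emph{important} if it is inclusion-wise minimal and there is no $(X,Y)$-cut $S'$ with $|S'|\le|S|$ whose source side properly contains that of $S$. We write $y$ for the singleton $\{y\}$ in this notation. Important cuts were introduced by Marx~\cite{Marx}, and we need two standard facts about them.

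\begin{proposition}[{\cite[Proposition 8.35]{Book}}]\label{prop:push}
For every $(X,Y)$-cut $S$ in a directed graph, there is an important $(X,Y)$-cut $S'$ with $|S'|\le|S|$ whose source side contains the source side of $S$.
\end{proposition}

\begin{theorem}[{\cite[Theorem 8.36]{Book}}]\label{thm:enum}
A directed graph with $n$ vertices and $m$ arcs has at most $4^s$ important $(X,Y)$-cuts of size at most $s$. For $s\ge1$, they can be listed in $\OO(4^ss^2(n+m))$ time.
\end{theorem}

For $A\subseteq V(H)$, let $H^A$ be the graph obtained from $H$ by adding a new vertex $t$ and an arc $(a,t)$ for each $a\in A$. The next lemma confines the vertices of $A$ that $y$ reaches to one of at most $4^s$ sets, each of size at most $s$.

\begin{lemma}\label{lem:frame}
Let $y\in A\subseteq V(H)$, let $F$ be a set of arcs, and let $R$ be the set of vertices reachable from $y$ in $H-F$. Suppose that $|R\cap A|+|\delta^+_H(R)|\le s$.
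\begin{enumerate}
\item Some important $(y,t)$-cut of size at most $s$ in $H^A$ has $R$ in its source side.
\item The source side of any $(y,t)$-cut of size at most $s$ in $H^A$ has at most $s$ vertices of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $\delta^+_{H^A}(R)$ is a $(y,t)$-cut of size $|R\cap A|+|\delta^+_H(R)|$. Its source side is $R$, because every vertex of $R$ is reachable from $y$ inside $R$. Proposition~\ref{prop:push} now gives the first statement. For the second, if $a\in A$ is on the source side of a cut, then the arc $(a,t)$ belongs to that cut.
\end{proof}

\section{Solving DFVS Compression}

As in~\cite{Book,XX}, we pass to a problem in which arcs are deleted but the hint is still a set of vertices. We allow the hint to have any size.

\begin{problem}[DFAS-V]
Given a directed graph $G$, an integer $k$, and a dfvs $W$ of $G$, find a minimum dfas of $G$ if its size is at most $k$, and otherwise report that there is no dfas of size at most $k$.
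\end{problem}

\begin{lemma}\label{lem:reduce}
An instance $(G,W,k)$ of DFVS Compression can be reduced in linear time to an instance $(G',W',k)$ of DFAS-V with $|W'|=|W|$.
\end{lemma}

\begin{proof}
For each vertex $v$ of $G$, the graph $G'$ has two vertices $v^{\rm in},v^{\rm out}$ and the arc $(v^{\rm in},v^{\rm out})$. For each arc $(u,v)$ of $G$, it has the arc $(u^{\rm out},v^{\rm in})$. The cycles of $G'$ are exactly the cycles of $G$ with each vertex $v$ replaced by $v^{\rm in},v^{\rm out}$. Hence $W'=\{w^{\rm out}:w\in W\}$ is a dfvs of $G'$.

If $X$ is a dfvs of $G$, then $\{(v^{\rm in},v^{\rm out}):v\in X\}$ is a dfas of $G'$ of the same size. Conversely, let $F$ be a dfas of $G'$, and let $X$ consist of the vertices $v$ for which $v^{\rm in}$ or $v^{\rm out}$ is the head of an arc of $F$. Then $|X|\le|F|$. A cycle of $G-X$ would give a cycle of $G'-F$, so $X$ is a dfvs. Thus the two optima are equal, and a minimum dfas of $G'$ yields a minimum dfvs of $G$ in linear time.
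\end{proof}

\section{Solving DFAS-V}

Fix an instance $(G,W,k)$ of DFAS-V. We call the vertices of $W$ \emph{terminals}. We assume $W\ne\emptyset$, since otherwise $G$ is acyclic.

\begin{definition}
Let $H$ be an induced subgraph of $G$. The graph $\spl(H)$ is obtained from $H$ by adding a new vertex $w^-$ for each terminal $w$ of $H$, and replacing every arc $(u,w)$ by $(u,w^-)$. We write $T_H$ for the set of new vertices, and we identify the arcs of $\spl(H)$ with those of $H$. For $R\subseteq V(H)$, let $\partial_H(R)=\delta^+_{\spl(H)}(R)$.
\end{definition}

In $\spl(H)$, no arc enters a terminal and no arc leaves $T_H$. Since $G-W$ is acyclic, so is $\spl(H)$. Seen in $H$, the set $\partial_H(R)$ consists of the arcs whose tail is in $R$ and whose head is a terminal or lies outside $R$.

\begin{observation}\label{obs:hit}
Every cycle of $H$ that has a vertex in $R$ contains an arc of $\partial_H(R)$.
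\end{observation}

\begin{proof}
Follow the cycle from a vertex of $R$, and take the first arc whose head is a terminal or lies outside $R$. There is such an arc, because the cycle contains a terminal. Its tail is in $R$.
\end{proof}

Earlier algorithms fix an order of the terminals and then modify the solution so that it consists of important cuts. Our order will be chosen according to the solution, so we need a single solution that consists of important cuts for every order compatible with it. Fix a numbering $p$ of the vertices of $\spl(G)$ that strictly increases along every arc.

\begin{definition}
A dfas $F$ of $G$ is \emph{extremal} if it has minimum size and, subject to this, maximizes $\sum_{e\in F}p(\tail(e))$. Given $F$, a set $C\subseteq V(G)$ is \emph{closed} if $\delta^+_G(C)\subseteq F$.
\end{definition}

\begin{lemma}\label{lem:crucial}
Let $F$ be an extremal dfas, let $C$ be closed, and let $H=G-C$. Let $y$ be a terminal of $H$, and suppose that the set $R$ of vertices reachable from $y$ in $H-F$ contains no other terminal. Then $S=\partial_H(R)$ is contained in $F$, and it is an important $(y,T_H)$-cut in $\spl(H)$ with source side $R$.
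\end{lemma}

\begin{proof}
Let $(u,v)$ be an arc of $H-F$ with $u\in R$. Then $v\in R$, and $v\ne y$ because $H-F$ is acyclic. So $v$ is not a terminal, and $(u,v)\notin S$. This proves $S\subseteq F$. It also shows that every path from $y$ in $H-F$ is a path in $\spl(H)-S$. Hence $S$ is a $(y,T_H)$-cut with source side $R$.

We next prove an exchange property:
\begin{equation}\label{eq:exchange}
\text{if } R\subseteq Q\subseteq V(H), \text{ then } (F\setminus S)\cup\partial_H(Q) \text{ is a dfas of } G.
\end{equation}
Let $Z$ be a cycle of $G$. There are four cases.
\begin{itemize}
\item If $Z$ has vertices both inside and outside $C$, then it has an arc of $\delta^+_G(C)\subseteq F$. The tail of this arc is in $C$, so the arc is not in $S$.
\item If $Z$ lies inside $C$, then it has an arc of $F$ with tail in $C$, which is again not in $S$.
\item If $Z$ lies in $H$ and avoids $Q$, then it has an arc of $F$ with tail outside $R$, which is not in $S$.
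\item If $Z$ lies in $H$ and meets $Q$, then it has an arc of $\partial_H(Q)$ by Observation~\ref{obs:hit}.
\end{itemize}
This proves~\eqref{eq:exchange}.

Since $F$ is a minimum dfas and $S\subseteq F$, property~\eqref{eq:exchange} gives $|\partial_H(Q)|\ge|S|$ whenever $R\subseteq Q\subseteq V(H)$. Every $(R,T_H)$-cut in $\spl(H)$ contains $\partial_H(Q)$, where $Q$ is its source side, and so it has at least $|S|$ arcs. By Menger's theorem, $\spl(H)$ has a family $\mathcal P$ of $|S|$ arc-disjoint paths from $R$ to $T_H$.

By Proposition~\ref{prop:push}, there is an important $(y,T_H)$-cut $S'$ with $|S'|\le|S|$ and source side $R'\supseteq R$. We have $S'=\partial_H(R')$, and it remains to show that $S'=S$. Each path of $\mathcal P$ leaves both $R$ and $R'$. Counting arcs, we see that $|S'|=|S|$, that each path of $\mathcal P$ has exactly one arc of $S$ and exactly one arc of $S'$, and that all arcs of $S\cup S'$ lie on these paths. A path cannot leave $R'$ before it leaves $R$. So on each path, the arc of $S'$ equals the arc of $S$ or comes after it. If $S'\ne S$, then
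\[
\sum_{e\in S'}p(\tail(e))>\sum_{e\in S}p(\tail(e)).
\]
By~\eqref{eq:exchange}, $(F\setminus S)\cup S'$ is a dfas of size at most $|F|$. Hence it is a minimum dfas, and the union is disjoint. The displayed inequality then contradicts the extremality of $F$.
\end{proof}

We can now describe the algorithm. It has two global variables: an induced subgraph $H$, initially $G$, and an arc set $\Sol$, initially empty. A \emph{run} consists of the call $\Clear(W)$ to the recursive procedure in Algorithm~\ref{alg:clear}, and its output is $\Sol$. An \emph{iteration} is one execution of Steps 1--6. In the intended run, Steps 2--4 find the other terminals that the pivot reaches, Step 5 removes them, and Step 6 removes the pivot by means of Lemma~\ref{lem:crucial}.

\begin{algorithm}
\caption{$\Clear(A)$, for a set $A$ of terminals of $H$}\label{alg:clear}
\smallskip
While $A$ contains a vertex of $H$, do the following.
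\begin{enumerate}\setlength{\itemsep}{1pt}
\item Replace $A$ by $A\cap V(H)$. Guess a \emph{pivot} $y\in A$.
\item Guess an integer $s$ with $1\le s\le k+|W|$.
\item Guess an important $(y,t)$-cut of size at most $s$ in $H^A$. Let $U$ be the set of vertices of $A$ on its source side.
\item Guess a set $A'\subseteq U\setminus\{y\}$.
\item Call $\Clear(A')$.
\item Guess an important $(y,T_H)$-cut $S$ of size at most $s$ in $\spl(H)$. Add $S$ to $\Sol$, and delete the source side of $S$ from $H$.
\end{enumerate}
\end{algorithm}

The guesses are read from a binary \emph{advice string}. Fix an order of the terminals.
\begin{itemize}
\item In Step 1, one bit says whether $y$ is the first vertex of $A$. If it is not, $\lceil\log|A|\rceil$ further bits give its position in $A$.
\item In Step 2, the integer $s$ is written in unary, with $s$ bits.
\item In each of Steps 3 and 6, $2s$ bits give a position in the list produced by Theorem~\ref{thm:enum}.
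\item In Step 4, one bit is read for each vertex of $U\setminus\{y\}$. These are at most $s-1$ bits, since $y\in U$ and the cut contains the arc $(a,t)$ for every $a\in U$.
\end{itemize}
The run aborts if the advice runs out or gives a value out of range. Not counting its recursive call, an iteration therefore reads at most
\begin{equation}\label{eq:bits}
6s \text{ bits if $y$ is the first vertex of $A$,}\qquad 6s+\lceil\log|A|\rceil \text{ bits otherwise.}
\end{equation}

The algorithm performs one run for each advice string of length
\[
B=14\,(k+|W|)\log^*|W|.
\]
If some run outputs a set of size at most $k$, the algorithm returns a smallest output. Otherwise it reports that there is no dfas of size at most $k$.

\subsection{The Analysis}

We first check that wrong guesses do no harm.

\begin{lemma}\label{lem:sound}
Every run has at most $|W|$ iterations in total. If it does not abort, then its output is a dfas of $G$.
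\end{lemma}

\begin{proof}
No arc of $\spl(H)$ enters a terminal, so the pivot is the only terminal deleted in Step 6. By induction on $|A|$, a call $\Clear(A)$ deletes no terminal outside $A$. In particular, $y$ is still in $H$ when Step 6 is reached. The pivot of an iteration is not available to the iterations nested in it, and it is deleted before any later iteration starts. Hence distinct iterations have distinct pivots.

A run that does not abort deletes all terminals, and so it deletes a vertex of every cycle $Z$ of $G$. Consider the first execution of Step 6 that deletes a vertex of $Z$, and let $R$ be the deleted set. At that moment $Z$ is a cycle of $H$ that meets $R$, and $S=\partial_H(R)$. By Observation~\ref{obs:hit}, an arc of $Z$ is added to $\Sol$.
\end{proof}

The main point is that $B$ bits of advice are enough.

\begin{lemma}\label{lem:advice}
If $G$ has a dfas of size at most $k$, then some advice string of length $B$ makes the run output a minimum dfas.
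\end{lemma}

\begin{proof}
Let $F$ be an extremal dfas, so $|F|\le k$. For $X\subseteq V(G)$, define
\[
\omega(X)=|X\cap W|+|\{e\in F:\tail(e)\in X\}|.
\]
This function is additive over disjoint sets, and $\omega(V(G))\le k+|W|$. For $X\subseteq V(H)$, let $R_H(X)$ be the set of vertices reachable from $X$ in $H-F$. The \emph{weight} of a terminal $y$ of $H$ is $\omega(R_H(y))$. It is at least $1$, and it cannot increase when vertices are deleted from $H$.

No arc of $H-F$ leaves $R_H(X)$. This has two consequences, for $H'=H-R_H(X)$:
\begin{enumerate}
\item[(a)] if $V(G)\setminus V(H)$ is closed, then so is $V(G)\setminus V(H')$;
\item[(b)] $R_{H'}(Y\setminus R_H(X))=R_H(Y)\setminus R_H(X)$ for every $Y\subseteq V(H)$.
\end{enumerate}

We now specify the guesses. Consider an iteration, with $H$ and $A$ as they are after the replacement in Step 1. Call a terminal of $A$ \emph{heavy} if its weight is more than $\log|A|$.
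\begin{quote}
\emph{Pivot rule.} If $A$ has a heavy terminal, let $y$ be a heavy terminal of minimum weight. Otherwise let $y$ be the first vertex of $A$.
\end{quote}
In Steps 2 and 4 we choose
\begin{equation}\label{eq:choice}
s=\omega(R_H(y)),\qquad A'=(R_H(y)\cap W)\setminus\{y\}.
\end{equation}
The first claim shows that these choices can be made. Call a pair $(H,A)$ \emph{proper} if $A\subseteq V(H)$, the set $V(G)\setminus V(H)$ is closed, and $R_H(A)\cap W=A$. The initial pair $(G,W)$ is proper.

\begin{claim}\label{cl:run}
Suppose that $\Clear(A)$ is called with $(H,A)$ proper. The cuts in Steps 3 and 6 can be chosen so that all iterations of the call, including nested ones, follow the pivot rule and~\eqref{eq:choice}, and only arcs of $F$ are added to $\Sol$. Each iteration, together with its recursive call, deletes exactly the set $R_H(y)$ computed at its start. The whole call deletes exactly the set $R_H(A)$ computed at its start.
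\end{claim}

We use induction on $|A|$. The case $A=\emptyset$ is trivial. Consider the first iteration, with pivot $y$, and put $R=R_H(y)$ and $s=\omega(R)$. Then $1\le s\le k+|W|$. Since $(H,A)$ is proper, $R\cap W=R\cap A$. Since $\delta^+_H(R)\subseteq F$, we have $|R\cap A|+|\delta^+_H(R)|\le s$. By Lemma~\ref{lem:frame}, Step 3 can choose a cut with $R\cap A\subseteq U$. So Step 4 can choose the set $A'$ of~\eqref{eq:choice}.

As $H-F$ is acyclic, no vertex of $A'$ reaches $y$ in $H-F$. Hence $R_H(A')\subseteq R\setminus\{y\}$, and $(H,A')$ is proper. By induction, Step 5 deletes exactly $R_H(A')$. Let $H'$ be the resulting graph. By (a), $V(G)\setminus V(H')$ is closed. By (b), $R_{H'}(y)=R\setminus R_H(A')$, and the only terminal in this set is $y$. Lemma~\ref{lem:crucial} shows that $S=\partial_{H'}(R_{H'}(y))$ is an important cut with source side $R_{H'}(y)$, and that $S\subseteq F$. The tails of its arcs lie in $R$, so $|S|\le s$. Step 6 chooses this cut, and the iteration has then deleted exactly $R$.

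By (a) and (b), the pair $(H-R,A\setminus R)$ is proper, and $R_{H-R}(A\setminus R)=R_H(A)\setminus R$. The remaining iterations are those of a call $\Clear(A\setminus R)$, to which the induction hypothesis applies. This proves Claim~\ref{cl:run}.

\medskip
Consider the run given by Claim~\ref{cl:run} for the call $\Clear(W)$. Its output is contained in $F$ and is a dfas by Lemma~\ref{lem:sound}, so it equals $F$. It remains to count the bits. The iterations of the call $\Clear(W)$ itself have \emph{depth} $1$. The iterations of the call made in Step 5 of an iteration of depth $d$ have depth $d+1$.

\begin{claim}\label{cl:depth}
Every iteration has depth at most $2\log^*|W|$.
\end{claim}

Take an iteration of depth $d$, with graph $H$, set $A$ and pivot $y$. We show that every $z\in A'$ has weight at most $\log|A|$ in $H$. If $A$ has no heavy terminal, this holds because $A'\subseteq A$. Otherwise $y$ is a heavy terminal of minimum weight. Since $R_H(z)\subseteq R_H(y)\setminus\{y\}$ and $y$ is a terminal, the weight of $z$ is strictly smaller than that of $y$. So $z$ is not heavy.

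An iteration of depth $d+1$ nested in this one has a pivot $z\in A'$, whose weight is still at most $\log|A|$. By~\eqref{eq:choice}, the set it passes to its recursive call has fewer than $\log|A|$ terminals. Hence every nested iteration of depth $d+2$ works with fewer than $\log|A|$ terminals.

By induction on $j\ge1$, an iteration of depth $2j+1$ works with fewer than $\log^{(j)}|W|$ terminals. Every iteration has at least one terminal, so there is no iteration of depth $2j+1$ for $j=\log^*|W|$. This proves Claim~\ref{cl:depth}.

\medskip
Finally, consider one iteration, without its recursive call. If its pivot is heavy, then the integer $s$ exceeds $\log|A|$, and so $\lceil\log|A|\rceil\le s$. If its pivot is not heavy, then it is the first vertex of $A$. In both cases, by~\eqref{eq:bits}, the iteration reads at most
\[
7s=7\,\omega(R_H(y))
\]
bits. Two iterations of the same depth are not nested, so by Claim~\ref{cl:run} their sets $R_H(y)$ are disjoint. All iterations of one depth therefore read at most $7\,\omega(V(G))\le7(k+|W|)$ bits together. By Claim~\ref{cl:depth}, the run reads at most $14(k+|W|)\log^*|W|=B$ bits. Padding the advice to length $B$ completes the proof.
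\end{proof}

\begin{theorem}\label{thm:dfasv}
DFAS-V can be solved in $2^{\OO((k+|W|)\log^*|W|)}(n+m)$ time.
\end{theorem}

\begin{proof}
The algorithm is correct by Lemmas~\ref{lem:sound} and~\ref{lem:advice}. It performs $2^B$ runs, each with at most $|W|$ iterations. An iteration lists the important cuts of size at most $s\le k+|W|$ in two graphs of size $\OO(n+m)$, and its other operations take linear time. By Theorem~\ref{thm:enum}, the total time is
\[
\OO\bigl(2^B\cdot|W|\cdot4^{k+|W|}(k+|W|)^2(n+m)\bigr)=2^{\OO((k+|W|)\log^*|W|)}(n+m).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:reduce} and Theorem~\ref{thm:dfasv}, DFVS Compression can be solved in $\OO(f(k)(n+m))$ time, where $f(k)=2^{c(k+1)\log^*(k+1)}$ for a large enough integer $c$. This function satisfies the conditions of Lemma~\ref{lem:linear}, and the theorem follows.
\end{proof}

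The standard reduction from arcs to vertices extends the result to Directed Feedback Arc Set.

\begin{corollary}
Whether a directed graph, possibly with parallel arcs, has a dfas of size at most $k$ can be decided in $2^{\OO(k\log^*k)}(n+m)$ time.
\end{corollary}

\begin{proof}
Build a graph $G^*$ with $k+1$ copies of each vertex of $G$ and one vertex $x_e$ for each arc $e=(u,v)$. Add arcs from all copies of $u$ to $x_e$, and from $x_e$ to all copies of $v$. The size of $G^*$ is $\OO((k+1)(n+m))$. A cycle of $G^*$ projects to a closed walk of $G$, so a dfas $F$ of $G$ gives the dfvs $\{x_e:e\in F\}$ of $G^*$. Conversely, a dfvs $X$ of $G^*$ with $|X|\le k$ misses a copy of every vertex, so $\{e:x_e\in X\}$ is a dfas of $G$. Now apply Theorem~\ref{thm:main} to $G^*$.
\end{proof}

\section{Conclusion}

We have shown that DFVS can be solved in $2^{\OO(k\log^*k)}(n+m)$ time. In particular, $2^{o(k\log k)}(n+m)$ time is possible, and so is $\OO((k/c)^k(n+m))$ time for every constant $c$. The improvement is asymptotic, and we have not tried to reduce the constant in the exponent.

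Our result falls short of a single-exponential algorithm by the factor $\log^*k$ in the exponent. This factor arises because a terminal or a solution arc may be paid for again at every depth of the recursion. We do not know how to pay for each of them only a constant number of times, and the existence of a $2^{\OO(k)}n^{\OO(1)}$-time algorithm for DFVS remains open.

\end{document}
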